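\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
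\DeclareMathOperator{\CLE}{CLE}

\begin{document}

\title{Universality of CLE for locally enhanced random walk loop soups throughout the subcritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the random walk loop soup on $\Z^2$ with an arbitrary symmetric local enhancement. The loops may be thickened by any fixed amount, and any independent Poisson family of bounded connections, such as Bernoulli percolation, may be added. We prove that each such model has a single critical intensity. Below it, the outermost clusters converge to the same $\CLE_\kappa$ as without the enhancement. Above it, one cluster surrounds the whole bulk of the domain. Earlier convergence results either discard the microscopic loops or rely on an exact computation for the Gaussian free field. In contrast, we obtain conformal invariance directly, by deforming the domain in small steps and paying for each step with a sprinkling of loops.
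\end{abstract}

\section{Introduction}

The Brownian loop soup of Lawler and Werner~\cite{LW04} is a conformally invariant Poisson collection of planar loops. Sheffield and Werner~\cite{SW12} proved that in a simply connected domain it forms a single cluster when its intensity $\alpha$ exceeds $\frac12$. For $\alpha\le\frac12$, the outer boundaries of its outermost clusters form the conformal loop ensemble $\CLE_\kappa$, where
\begin{equation}\label{eq:kappa}
\alpha=\frac{(3\kappa-8)(6-\kappa)}{4\kappa},\qquad \kappa\in(\tfrac83,4].
\end{equation}

The macroscopic loops of the random walk loop soup converge to Brownian loops~\cite{LTF07}. This does not imply convergence of clusters, since chains of microscopic loops could glue clusters that are disjoint in the continuum. Van de Brug, Camia and Lis~\cite{BCL16} proved convergence after discarding the microscopic loops. Lupu~\cite{Lup19} then removed the cutoff, using an exact formula for the Gaussian free field on the metric graph. The difficulty is real: Cai and Ding~\cite{CD25} showed that such gluing does occur for the critical metric graph soup in dimension three.

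Does the planar limit depend on the microscopic rule for making connections? Suppose, for instance, that Bernoulli percolation with parameter $p$ is superposed on the loop soup. The CLE percolations of Miller, Sheffield and Werner~\cite{MSW17} suggest the following picture: there is one critical value of $p$, the extra edges are invisible below it, and they destroy the carpet above it. The available methods concern weak perturbations. Lupu's argument requires domination by the critical metric graph soup. The four-arm estimates of Gao, Nolin and Qian~\cite{GNQ24} show that sufficiently sparse microscopic obstacles do not block the carpet. To our knowledge, it has remained open whether there can be an intermediate phase, in which microscopic connections enlarge the limiting clusters without making them percolate.

In this paper, we show that there is no such phase, for every symmetric local enhancement and with no smallness assumption. The results are stated in Section~\ref{sec:results}, and examples are given in Section~\ref{sec:applications}.

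\subsection{Locally enhanced loop soups}\label{sec:results}

The random walk loop measure gives mass $n^{-1}4^{-n}$ to each rooted nearest-neighbor loop of length $n\ge2$ in $\Z^2$. The \emph{filling} of a bounded set is the complement of the unbounded component of the complement of its closure. Let $\mathbb L$ be either $\Z^2$ or its dual lattice. A \emph{grain} is the filling of a finite connected subgraph of $\mathbb L$.

\begin{definition}\label{def:enhancement}
A local enhancement of range $R$ consists of
\begin{itemize}
\item a map $G$ from loops to grains such that $\ell\subset G(\ell)$ and every point of $\partial G(\ell)$ is within distance $R$ of $\ell$;
\item a measure $\nu$ on the grains of diameter at most $R$, giving finite mass to each grain.
\end{itemize}
We require that $G$ commute with the symmetries of $\Z^2$ and that $\nu$ be invariant under them.
\end{definition}

Let $\mu_\delta$ be the image of the random walk loop measure under $\ell\mapsto\delta G(\ell)$, and let $\nu_\delta$ be the image of $\nu$ under scaling by $\delta$. The \emph{enhanced soup} of intensity $\alpha$ and mesh $\delta$ is the Poisson process of grains with intensity measure $\alpha\mu_\delta+\nu_\delta$. We denote its law by $\P_\alpha$, and we let $\delta\to0$ along reciprocals of integers. A \emph{cluster} is a connected component of a union of grains. Working with filled grains does not change the outer boundaries of outermost clusters. For $\delta=1$, set
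\[
\alpha_c:=\inf\{\alpha>0:\text{for some $n$, the grains of diameter at most $n$ percolate}\},
\]
where to percolate means to have an unbounded cluster with positive probability.

Let $D$ be a bounded Jordan domain and $z\in D$. Among the clusters formed by the grains contained in $D$, let $F_\delta(z)$ be the largest filling that contains $z$ (the empty set if there is none). Define $F(z)$ in the same way for the Brownian loop soup in $D$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every local enhancement we have $\alpha_c\le\frac12$, and the following holds in every bounded Jordan domain $D$.
\begin{enumerate}[(i)]
\item If $0<\alpha<\alpha_c$, the enhanced soups can be coupled with a Brownian loop soup of intensity $\alpha$ so that, for every $z\in D$,
\[
F_\delta(z)\to F(z)\quad\text{and}\quad\partial F_\delta(z)\to\partial F(z)
\]
in probability for the Hausdorff distance. In particular, the contours around any finite set of points converge jointly in law to the corresponding loops of $\CLE_\kappa$, with $\kappa$ given by \eqref{eq:kappa}.
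\item If $\alpha>\alpha_c$, then for every $z\in D$, any given compact subset of $D$ lies in $F_\delta(z)$ with probability tending to $1$.
\end{enumerate}
\end{theorem}

The main ingredient is a form of conformal invariance that we prove before identifying the limit. For a univalent map $\varphi$ on the unit disk $\D$ and $0<a<b<c<1$, let $\cC(\varphi;a,b,c)$ be the event that the grains contained in $\varphi(c\D)$ connect $\varphi(a\ol\D)$ to $\C\setminus\varphi(b\D)$.

\begin{theorem}\label{thm:comparison}
Let $0<\alpha<\alpha'<\alpha_c$ and $0<a<a'<b'<b<c<c'<1$. Let $\cF$ be a family of univalent maps on $\D$ that is compact for local uniform convergence. Then
\[
\limsup_{\delta\to0}\ \sup_{\varphi,\wt\varphi\in\cF}\Big(\P_\alpha[\cC(\varphi;a,b,c)]-\P_{\alpha'}[\cC(\wt\varphi;a',b',c')]\Big)\le0.
\]
\end{theorem}

The proof of Theorem~\ref{thm:comparison} rests on the following observation. For most intensities, the connections made at a scale $r$ are almost determined by the loops of size comparable to $r$, which are nearly Brownian. A conformal map with derivative close to $1$ therefore changes these connections only in rare places. The change can be compensated by adding a few loops \emph{of diameter larger than $r$}. The smaller scales are untouched, so the argument can be repeated at a much smaller scale without accumulating a cost in intensity. Finitely many such steps lead from any conformal map to any other.

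Theorem~\ref{thm:comparison} implies that if clusters approached the boundary of one simply connected domain, they would do so in all of them. Distinct clusters would then nearly touch, and a small increase of $\alpha$ would raise a crossing probability by a fixed amount. This cannot happen throughout an interval of intensities. Applying the resulting boundary estimate in the complement of a chain of large loops rules out microscopic gluing.

Several ideas here have precedents. The local comparisons follow the enhancement method of Aizenman and Grimmett~\cite{AG91} and the interpolation with sprinkling in~\cite{DGRS23}. Gradual interpolation was used by Kozma~\cite{Koz07} to obtain symmetries of loop-erased random walk. The small steps are an analog of the principle that stable states of monotone dynamical systems inherit connected groups of symmetries~\cite{MP89}. Revealing the loops attached to a set and uniformizing the remaining domain is the restriction argument of~\cite{SW12}, also used in~\cite{CG25} for the uniqueness of restriction measures.

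\subsection{Applications}\label{sec:applications}

First let $G(\ell)$ be the filling of $\ell$, and let $\nu$ give mass $-\log(1-p)$ to each edge. This is the loop soup superposed with Bernoulli bond percolation. Write $\alpha_c(p)$ for its critical intensity.

\begin{corollary}\label{cor:bernoulli}
We have $\alpha_c(p)>0$ if and only if $p<\frac12$. For every $\alpha\in(0,\frac12)$, the number $p_c(\alpha):=\sup\{p:\alpha_c(p)>\alpha\}$ lies in $(0,\frac12]$, and the convergence in Theorem~\ref{thm:main}(i) holds for all $p<p_c(\alpha)$. Except for at most countably many $\alpha$, the conclusion of Theorem~\ref{thm:main}(ii) holds for all $p>p_c(\alpha)$.
\end{corollary}

Next take $\nu=0$. Then $\alpha_c>0$ for every $G$, by Proposition~\ref{prop:positive}. This covers connecting loops that come within a fixed distance of each other. It also covers the \emph{vacant set}, the set of vertices visited by no loop, with nearest-neighbor adjacency. Indeed, let $G(\ell)$ be the filling of the union of the closed unit squares centered at the vertices of $\ell$. The sets $F_\delta(z)$ are then the holes of the vacant cluster of the boundary, and Theorem~\ref{thm:main} gives the following.

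\begin{corollary}
The vacant set of the planar random walk loop soup has a threshold $\alpha_*\in(0,\frac12]$. For $\alpha<\alpha_*$, the contours of the holes of the vacant cluster of the boundary converge to $\CLE_\kappa$ in the sense of Theorem~\ref{thm:main}(i). For $\alpha>\alpha_*$, this cluster avoids any given compact subset of $D$ with probability tending to $1$.
\end{corollary}

\medskip
\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects estimates on grains. Section~\ref{sec:sharp} treats the truncated models and proves Theorem~\ref{thm:main}(ii). We prove Theorem~\ref{thm:comparison} in Section~\ref{sec:comparison} and Theorem~\ref{thm:main}(i) in Section~\ref{sec:limit}. Section~\ref{sec:discussion} contains some remarks.

\section{Preliminaries}\label{sec:prelim}

We write $B(x,\rho)$ for a closed disk and $S^{(t)}$ for the closed $t$-neighborhood of $S$. For closed connected sets $A,A'$, we say that $A\lra A'$ \emph{in} a family of sets if $A$ and $A'$ lie in one component of the union of $A$, $A'$ and that family. A family \emph{contains a path} if its union does. The abbreviation w.h.p.\ means with probability tending to $1$ as $\delta\to0$. Constants may depend on the enhancement. We use the Mecke and Russo formulas and the Harris and Poincar\'e inequalities for Poisson processes; see~\cite{LP17}.

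Let $\mu$ be the image of the Brownian loop measure under filling. We need the following known facts.
\begin{enumerate}[(F1)]
\item The measure $\mu$ restricted to a simply connected domain is conformally invariant~\cite{LW04}.
\item For $\alpha\le\frac12$ and a bounded Jordan domain $D$, the fillings of the outermost Brownian clusters are disjoint closed Jordan disks in $D$. Only finitely many exceed any given diameter, every loop lies in one of them, and a fixed point is a.s.\ interior to one of them. For $\alpha>\frac12$ there is a single cluster~\cite{SW12}.
\item The rescaled random walk loop soups can be coupled with a Brownian loop soup of the same intensity so that, in any bounded region and for any $r>0$, w.h.p.\ the loops of diameter larger than $r$ are in bijection, at uniform distance $o(1)$~\cite{LTF07}.
\item Almost surely, if finitely many loops of the Brownian soup are approximated uniformly, then the filling and the outer boundary of their union converge in Hausdorff distance~\cite[Theorem~3.5 and Section~5]{BCL16}. For $\alpha\le\frac12$, every cluster has finite connected subclusters whose fillings and outer boundaries converge to its own~\cite[Theorem~4.1]{BCL16}.
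\end{enumerate}

The filling of $S^{(t)}$ decreases to the filling of a compact set $S$ as $t\downarrow0$. Hence, by (F3) and (F4), the grain of a macroscopic lattice loop converges to the filling of the corresponding Brownian loop. In particular, $\mu_\delta\to\mu$ weakly for the Hausdorff distance, on bounded families of sets whose diameters are bounded below and whose boundary is $\mu$-null.

\begin{lemma}\label{lem:grains}
There are $c_0>0$ and $C_0\ge R$ such that the following holds for all $x\in\C$, $\rho\ge C_0\delta$ and $M\ge1$. Let $\mathcal E$ be the set of grains that meet $B(x,M\rho)$ and have diameter in $(\rho,M\rho]$.
\begin{enumerate}[(a)]
\item $\mu_\delta(\mathcal E)\le C(M)$.
\item $\mu_\delta\{g:B(x,\rho)\subset g\subset B(x,2\rho)\}\ge c_0$.
\item There is a nondecreasing function $\epsilon_M$ with $\epsilon_M(0+)=0$ such that, for each $u>0$ and $\delta/\rho$ small enough,
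\begin{gather*}
\sup_{S\text{ closed}}\mu_\delta\{g\in\mathcal E:0<\dist(g,S)\le u\rho\}\le\epsilon_M(u),\\
\mu_\delta\{g\in\mathcal E:\diam g\le(1+u)\rho\}\le\epsilon_M(u).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Weak convergence and the scale invariance of $\mu$ give (a), (b) and the second bound in (c). For (b), use the Brownian loops that wind around an annulus.

For the first bound in (c), rescale so that $\rho=1$. Discard the loops whose rescaled duration is outside $[t_0,t_0^{-1}]$. The mass lost tends to $0$ with $t_0$. What remains is a mixture of random walk bridges of bounded total mass.

If $0<\dist(g,S)\le u$, the loop comes within $2u$ of $S$ but neither hits nor surrounds any point of $S$. By time reversal, at the cost of a factor $2$, it comes that close during its first half. By the local central limit theorem, the first three quarters of the bridge have bounded density with respect to simple random walk. Once the walk is within $2u$ of a point of $S$, it surrounds that point within time $t_0/4$ with probability tending to $1$, as $\delta\to0$ and then $u\to0$. This follows from the strong Markov property and Donsker's theorem, and it is uniform in $S$. Let $u\to0$ and then $t_0\to0$.
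\end{proof}

\begin{lemma}\label{lem:coupling}
In the coupling (F3), fix $r>0$, a bounded region and a closed set $S$. Then w.h.p.\ two grains of diameter larger than $r$ in that region intersect if and only if the corresponding filled Brownian loops do. The same holds for the intersection of such a grain with $S$.
\end{lemma}

\begin{proof}
If the limiting sets are disjoint, they are at positive distance, and so are their approximations. Otherwise the approximations are at distance $o(1)$. By Lemma~\ref{lem:grains}(c) and the Mecke formula, they then intersect w.h.p.
\end{proof}

Taking $S=D^c$ shows that the bijection also respects containment in $D$.

\begin{lemma}\label{lem:thick}
Consider the event $A\lra A'$ in a family consisting of finitely many fixed compact connected sets and a Poisson process of grains. Suppose that the process has intensity at most $\alpha\mu_\delta$ and is supported on a set $\mathcal E$ of finite mass. Replacing each of its grains $g$ by $g^{(t)}$ increases the probability of the event by at most
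\[
2\alpha\sup_{S\text{ closed}}\mu_\delta\{g\in\mathcal E:0<\dist(g,S)\le t\}.
\]
\end{lemma}

\begin{proof}
Given their number, the grains are independent. Replace them one at a time. When $g$ is replaced, condition on the other sets, and let $S,S'$ be the components of $A,A'$ without $g$. The replacement matters only if $g^{(t)}$ meets both $S$ and $S'$ while $g$ misses one of them. Sum over the grains and take expectations.
\end{proof}

Let $Y$ be a $\{0,1\}$-valued function of the grains of diameter at most $m$ in a bounded region. Call $Y$ \emph{monotone} if $Y(\cG\cup\cG')\le Y(\cG\cup\{g\})$ whenever $g$ is a grain of diameter at most $m$ containing every member of $\cG'$. Taking $\cG'=\emptyset$ shows that $Y$ is increasing. For a Poisson process $\cG$ of grains, put
\[
I_s(Y):=\int_{s<\diam g\le8s}\P[Y(\cG)=0,\ Y(\cG\cup\{g\})=1]\,\mu_\delta(dg),
\]
and let $\cG_{>s}$ be the set of its grains of diameter larger than $s$.

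\begin{lemma}\label{lem:variance}
If $Y$ is monotone and $C_0\delta\le s\le m/8$, then $\E\Var(Y\mid\cG_{>s})\le C I_s(Y)$.
\end{lemma}

\begin{proof}
Partition the plane into squares $S$ of side $s$, with centers $x_S$. Assign each grain of diameter at most $s$ to the square containing its lexicographically smallest point, so that it lies in $B(x_S,2s)$. Let $Y^S$ be the value of $Y$ after resampling the grains assigned to $S$. The Efron--Stein inequality gives
\[
\E\Var(Y\mid\cG_{>s})\le\sum_S\P[Y=0,\ Y^S=1].
\]
If $Y=0$ and $Y^S=1$, then $Y(\cG\cup\{g\})=1$ whenever $B(x_S,2s)\subset g\subset B(x_S,4s)$. These grains have mass at least $c_0$ and diameters in $(s,8s]$. Each of them is counted for a bounded number of squares.
\end{proof}

\section{The truncated models}\label{sec:sharp}

Take $\delta=1$ for the next lemma. Let $h(\alpha,n,L)$ be the probability that the grains of diameter at most $n$ contain a path crossing a $2L\times6L$ lattice rectangle in the short direction.

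\begin{lemma}\label{lem:boost}
For $\alpha,\theta>0$ there is $K_0$ with the following property. If $n\ge C_0$, $L\ge K_0n$ and $h(\alpha,n,L)\ge\theta$, then the grains of diameter at most $L/10$ percolate. Moreover, they cross any rectangle of fixed shape in the long direction with probability tending to $1$ as its size tends to infinity.
\end{lemma}

\begin{proof}
Let $m\ge n$. Keep the grains of diameter at most $m$ at intensity $\alpha$, and add those of diameter in $(m,8m]$ at intensity $t\in[0,\alpha]$. Let $Y$ be the crossing indicator and $f(t)=\E Y$. Russo's formula gives $f'=I_m(Y)$. Lemma~\ref{lem:variance} and the Poincar\'e inequality give
\[
f(1-f)=\E\Var(Y\mid\cG_{>m})+\Var\E[Y\mid\cG_{>m}]\le(C+t)f'.
\]
So $\log\frac{h}{1-h}$ increases by at least $\alpha/(C+\alpha)$ when $m$ is replaced by $8m$. If $K_0$ is large, then $h(\alpha,L/10,L)$ is as close to $1$ as we wish.

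Declare an edge of $\mathbb L$ open if it lies in a grain of diameter at most $L/10$. This bond percolation is positively associated and invariant under the lattice symmetries. By~\cite[Theorem~1]{KST23}, for all such models the probability of a long crossing is at least a universal increasing homeomorphism of $[0,1]$ applied to the probability of a short crossing. Hence long crossings of $6L\times2L$ rectangles also have probability close to $1$.

Call a bond of $4L\Z^2$ good if the $6L\times2L$ rectangle around it is crossed lengthwise and its two end squares are crossed transversally. The good bonds have bounded range of dependence and density close to $1$. They therefore dominate supercritical Bernoulli percolation~\cite{LSS97}, which proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Some truncation $n\ge C_0$ percolates at intensity $\alpha$. An unbounded cluster that meets $[-L,L]^2$ crosses one of four $2L\times6L$ rectangles in the short direction. So $h(\alpha,n,L)$ is bounded below for large $L$. By Lemma~\ref{lem:boost}, w.h.p.\ crossings of finitely many rectangles form a circuit in $D$ around any given compact set.
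\end{proof}

\begin{proposition}\label{prop:sub}
Let $0<\alpha<\alpha_c$ and $M,\theta>0$.
\begin{enumerate}[(a)]
\item The probability that the grains of diameter at most $r$ contain a path of diameter at least $Kr$ meeting $B(x,MKr)$ tends to $0$ as $K\to\infty$, uniformly in $x$ and $r\ge C_0\delta$.
\item There is $c>0$ such that, if $\delta/r$ is small enough, then with probability at least $c$ these grains contain no path of diameter at least $\theta r$ meeting $B(x,Mr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
No truncation percolates, so Lemma~\ref{lem:boost} shows that $h(\alpha,n,L)\to0$ as $L/n\to\infty$, uniformly in $n\ge C_0$. A path as in (a) crosses in the short direction one of a bounded number of rectangles of size comparable to $Kr$. This proves (a).

For (b), choose $K\ge\theta$ so that the probability in (a), with $M/\theta$ in place of $M$, is at most $\frac12$. Apply this at scale $\theta r/K$. Independently, with probability bounded below by Lemma~\ref{lem:grains}(a), no grain of diameter in $(\theta r/K,r]$ meets $B(x,(M+\theta)r)$.
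\end{proof}

It follows that $\alpha_c\le\frac12$. Indeed, if $\alpha>\frac12$, then by (F2) the Brownian soup in $\D$ contains a finite chain of loops of diameter larger than $1$. By Lemma~\ref{lem:coupling} the same holds w.h.p.\ for the grains contained in $\D$. This is incompatible with Proposition~\ref{prop:sub}(b).

\begin{proposition}\label{prop:positive}
Suppose that under $\P_0$ the probability of a path from $B(0,L)$ to $\partial B(0,2L)$ tends to $0$ as $L\to\infty$. Then $\alpha_c>0$.
\end{proposition}

\begin{proof}
We use the renormalization of~\cite{Gou08}. Let $\pi(L)$ be the supremum over $x$ of the probability that the grains of diameter at most $L$ connect $B(x,10L)$ to $\partial B(x,20L)$. Consider such a crossing at scale $100L$. Either a grain of diameter in $(L,100L]$ meets the outer disk, or there are two distant, hence independent, crossings at scale $L$, with centers in a bounded net. By Lemma~\ref{lem:grains}(a),
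\[
\pi(100L)\le C\pi(L)^2+C\alpha\qquad(L\ge C_0),
\]
with $C\ge1$. For some $L_0\ge C_0$ and all small $\alpha$, we have $\pi(L_0)\le1/(2C)$ and $C\alpha\le1/(4C)$. Then $\pi(100^jL_0)\le\frac12$ for all $j$. If a truncation percolated, ergodicity would give $\pi(L)\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bernoulli}, assuming Theorem~\ref{thm:main}]
For $p<\frac12$, Proposition~\ref{prop:positive} applies~\cite{Kes80}. For $p\ge\frac12$, short crossings have probability at least $\frac12$, so $\alpha_c(p)=0$ by Lemma~\ref{lem:boost}.

Lupu's convergence theorem~\cite{Lup19} and Theorem~\ref{thm:main}(ii) give $\alpha_c(0)=\frac12$. The loops of length $2$ on a given edge have mass $\frac1{16}$, so domination gives $\alpha_c(p)\ge\frac12+16\log(1-p)$. Thus $p_c(\alpha)\in(0,\frac12]$.

The function $\alpha_c(p)$ is nonincreasing, so $p<p_c(\alpha)$ implies $\alpha<\alpha_c(p)$. Likewise $p>p_c(\alpha)$ implies $\alpha>\alpha_c(p)$, unless $\alpha_c$ equals $\alpha$ on an interval. There are at most countably many such $\alpha$.
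\end{proof}

\section{Conformal comparison}\label{sec:comparison}

In this section we prove Theorem~\ref{thm:comparison}. Fix $\alpha<\alpha'<\alpha_c$ and let $\eps=(\alpha'-\alpha)/2$. For $\beta\in[\alpha,\alpha+\eps]$ and $\rho>0$, let $\P_{\beta,\rho}$ be the law in which grains of diameter at most $\rho$ have intensity $\beta\mu_\delta+\nu_\delta$, and larger grains have intensity $\alpha'\mu_\delta$. Decreasing $\rho$ increases the configuration.

\subsection{Links and the choice of constants}

We first describe the sprinkling. Consider disks $B(x_i,\rho_i)$ with $\rho_i\ge C_0\delta$, such that each grain satisfies $B(x_i,\rho_i)\subset g\subset B(x_i,2\rho_i)$ for at most $C_1$ indices. By Lemma~\ref{lem:grains}(b), a Poisson process of intensity $\frac\eps2\mu_\delta$ contains independent subprocesses of such grains, one for each $i$, each nonempty with probability at least
\[
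q:=1-\exp(-\eps c_0/(2C_1)).
\]
We call the $i$-th subprocess the \emph{sprinkling} of the $i$-th disk. We will use two families of disks, and $C_1$ is an absolute constant that works for both.

Given integers $K,k$ and a scale $r>0$, let
\[
w=\delta\lfloor r/(k\delta)\rfloor,\qquad L=Kkw.
\]
For small $\delta$, we have $r/(2k)\le w\le r/k$ and $Kr/2\le L\le Kr$. A \emph{block} is a closed square of the grid $L\Z^2$. For a block $Q$, let $Q_j$ be the concentric square of side $(2j+1)L$.

A \emph{link} of $Q$ is a triple $e=(Q,x,y)$ with $x\in w\Z^2\cap Q$, $y\in w\Z^2\cap Q_1$ and $|x-y|\ge10w$. The number $n_*$ of links of a block depends only on $K$ and $k$. Let $Y_e$ be the indicator that $B(x,2w)\lra B(y,2w)$ in the grains of diameter at most $r$ that meet $Q_2$. This function is monotone.

We now fix constants in the following order. They do not depend on $r$ or $\beta$, and all estimates are understood for $\delta/r$ small enough.
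\begin{enumerate}[(C1)]
\item Choose $K\ge20$ so that, under $\P_{\alpha'}$, the grains of diameter at most $2r$ contain a path of diameter at least $L/2$ meeting a given disk of radius $2L$ with probability at most $q/2$. This is possible by Proposition~\ref{prop:sub}(a).
\item Let $m_*=\alpha'C(2)$, with $C(2)$ from Lemma~\ref{lem:grains}(a). Choose $k\ge22$ so that $2\alpha'\epsilon_2(22/k)\le qe^{-m_*}$.
\item Let $c_2>0$ be a lower bound, under $\P_{\alpha'}$, for the probability that the grains of diameter at most $2r$ contain no path of diameter at least $w$ meeting a given disk of radius $20L$. This exists by Proposition~\ref{prop:sub}(b). Put $\eta_0=qc_2^2/2$.
\item Choose an integer $J$ as in Lemma~\ref{lem:good} below, and put $s=8^{-J}r$.
\item Let $M=20K8^J$. Choose $u>0$ with $u\le\min\{1/(4k),8^{-J}/100\}$ and $10n_*\alpha'\epsilon_M(10\cdot8^Ju)\le\eta_0$. Put $\eta=u/(20K)$.
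\end{enumerate}

The \emph{medium} grains of a block $Q$ are the grains of diameter in $(s,r]$ that meet $Q_2$. Let $\ol Y_e(\omega)$ be the conditional expectation of $Y_e$ under $\P_\beta$, given that the medium grains are $\omega$. Call $\beta$ \emph{good for $(r,\delta)$} if
\begin{equation}\label{eq:good}
\sum_{e\text{ a link of }Q}\E_\beta|Y_e-\ol Y_e|\le\eta_0/8.
\end{equation}
Since $L\in\delta\Z$, this does not depend on $Q$.

\begin{lemma}\label{lem:good}
There is $J$ such that, whenever $\delta/r$ is small enough, the good $\beta\in[\alpha,\alpha+\eps]$ have Lebesgue measure at least $\eps/2$.
\end{lemma}

\begin{proof}
We have $\E_\beta|Y_e-\ol Y_e|=2\E_\beta\Var(Y_e\mid\cG_{>s})$. Conditioning on fewer grains increases the expected variance. Applying Lemma~\ref{lem:variance} at the scales $8^{-j}r$, and then Russo's formula, we get
\[
J\,\E_\beta\Var(Y_e\mid\cG_{>s})\le C\sum_{j=1}^JI_{8^{-j}r}(Y_e)\le C\frac{d}{d\beta}\E_\beta Y_e.
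\]
So the integral over $\beta$ of the left side of \eqref{eq:good} is at most $2Cn_*/J$. Choose $J$ to make this at most $\eps\eta_0/16$, and apply Markov's inequality.
\end{proof}

\subsection{One small deformation}

The point of the next proposition is that $\eta$ does not depend on $\rho$, and that the intensities $\beta$ and $\alpha'$ are the same on both sides.

\begin{proposition}\label{prop:step}
Let $0<a<a+\sigma<b-\sigma<b<c<1$ and $\rho,\zeta>0$. Let $\varphi,\wt\varphi$ be univalent on $\D$, with $|\wt\varphi'/\varphi'-1|\le\eta$ on $c\ol\D$. Then for all sufficiently small $r$, all sufficiently small $\delta$ depending on $r$, and every $\beta$ good for $(r,\delta)$,
\[
\P_{\beta,\rho}[\cC(\varphi;a,b,c)]\le\P_{\beta,r}[\cC(\wt\varphi;a+\sigma,b-\sigma,c)]+\zeta.
\]
\end{proposition}

\begin{proof}
Put $\psi=\wt\varphi\circ\varphi^{-1}$, so that $|\psi'-1|\le\eta$ on $\varphi(c\ol\D)$. Let
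\[
V=\wt\varphi(c\D),\quad\Omega=\wt\varphi(b\ol\D),\quad A=\wt\varphi(a\ol\D),\quad A'=\C\setminus\wt\varphi(b\D).
\]
Choose $\rho_1>0$ such that $\dist(\Omega,V^c)\ge10\rho_1$, and such that $\diam\psi^{-1}(S)\le\rho$ whenever $S\subset V$ has diameter at most $\rho_1$. Take $r\le\rho_1/(100K)$. From now on we consider only the blocks that meet $\Omega$.

\smallskip
\emph{Step 1: coupling.}
The \emph{source grains} are the images $\psi(g)$ of the grains $g\subset\varphi(c\D)$. The left side of the desired inequality is the probability that $A\lra A'$ in the source grains. Let $H(t)=\beta$ for $t\le\rho_1$ and $H(t)=\alpha'$ for $t>\rho_1$. By adding grains, we may assume that $g$ has intensity $H(\diam\psi(g))\mu_\delta(dg)+\nu_\delta(dg)$.

The \emph{target grains} are lattice grains in $V$, with intensity $H(\diam g)\mu_\delta(dg)+\nu_\delta(dg)$. A source or target grain is \emph{small} if its diameter is at most $r$, and \emph{large} otherwise.

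By (F1), the source and target intensity measures have the same finite weak limit on each of the diameter ranges $(s/2,r]$, $(r,\rho_1]$ and $(\rho_1,\infty)$. We can therefore realize both families through one Poisson process, whose points are pairs and singletons. A pair consists of a source grain and a target grain in the same range, at Hausdorff distance $o(1)$. The singletons of diameter larger than $s/2$ have total mass $o(1)$. In particular, w.h.p.\ every large source grain lies in the $w$-neighborhood of a large target grain. The points consisting of small grains are independent of the large grains.

\smallskip
\emph{Step 2: a coarse model.}
For a block $Q$, let $D_Q$ be the event that the small source grains contain a path from $Q$ to $\partial Q_1$. A link $e=(Q,x,y)$ is \emph{source-open} if these grains contain a path in $Q_1$ from $B(x,w)$ to $B(y,w)$. It is \emph{target-open} if $Y_e=1$ for the target grains. These are increasing events of the joint Poisson process. They depend only on its small points contained in the interior of $Q_3$.

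Give each block a type, source or target. The \emph{objects} are the $20w$-neighborhoods of the following sets: $A$, $A'$, the large target grains, and the blocks $Q$ of source type for which $D_Q$ holds. A link is \emph{open} if it is open in the sense given by the type of its block. Start from the components of the union of the objects. For each open link $(Q,x,y)$ with both $x$ and $y$ in this union, identify the components containing them. There is a \emph{coarse crossing} if $A$ and $A'$ end up identified.

Suppose that all blocks have source type, and that the event at the end of Step~1 holds. We claim that $A\lra A'$ in the source grains implies a coarse crossing. Let $U_0$ be the union of $A$, $A'$, the large source grains and the blocks for which $D_Q$ holds. The objects cover $U_0^{(15w)}$. A path in $\Omega$ from $A$ to $A'$ makes finitely many excursions between distinct components of $U_0$, and each is covered by small source grains.

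Such an excursion, from $z$ to $z'$, begins in a block $Q$ for which $D_Q$ fails. It therefore stays in $Q_1$. Choose grid points $x\in Q$ and $y\in Q_1$ within distance $w$ of $z$ and $z'$. If $|x-y|<10w$, the segment $[z,z']$ lies in $U_0^{(15w)}$. Otherwise $(Q,x,y)$ is source-open, and $x,y$ lie in the same components of the union of objects as $z,z'$. This proves the claim.

If instead all blocks have target type, a coarse crossing implies
\begin{equation}\label{eq:thickcross}
A^{(22w)}\lra(A')^{(22w)}\ \text{ in }\ \{g:g\text{ small target}\}\cup\{g^{(22w)}:g\text{ large target}\}.
\end{equation}

\smallskip
\emph{Step 3: local discrepancies are rare.}
Let $\Delta_Q$ be the event that some link of $Q$ is source-open but not target-open. By (C1), $\P[D_Q]\le q/2$. We show that
\begin{equation}\label{eq:defect}
\P[\Delta_Q]\le\eta_0.
\end{equation}
Let $z_0$ be the preimage under $\psi$ of the center of $Q$, and let $v\in\delta\Z^2$ be nearest to $\psi(z_0)-z_0$. For small $r$, the disk $B(z_0,10L)$ contains $\psi^{-1}(Q_3)$, and on this disk
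\begin{equation}\label{eq:translation}
|\psi(z)-z-v|\le10\eta L+\delta\le ur/2+\delta.
\end{equation}
Let $X$ be the family of target grains. Let $\wt X$ consist of the translates $g+v$, where $\psi(g)$ is a source grain. The grains of diameter at most $r$ meeting $Q_2$ have the same law in $X$ and in $\wt X$, namely that under $\P_\beta$. Denote the two families of medium grains by $\omega$ and $\wt\omega$.

Exclude the following three events:
\begin{itemize}
\item some $g$ meeting $B(z_0,10L)$, with $\psi(g)$ a source grain, has diameter within $2ur$ of $s$ or of $r$;
\item some target grain of diameter in $(s,r]$ is at distance in $(0,ur]$ from $Q_2$;
\item there is a singleton of diameter larger than $s/2$.
\end{itemize}
By Lemma~\ref{lem:grains}(c), their total probability is at most $3\alpha'\epsilon_M(10\cdot8^Ju)+o(1)$.

Outside these events, \eqref{eq:translation} has two consequences. First, if $e$ is source-open then $Y_e(\wt X)=1$. Indeed, pulling the path back by $\psi$ and translating it by $v$ moves it by at most $ur\le w$, and the grains covering the new path have diameter at most $r$. Second, each grain of $\wt\omega$ is within Hausdorff distance $ur$ of its partner in $X$, and this partner belongs to $\omega$.

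Define $\ol Y{}^+_e(\omega)$ like $\ol Y_e(\omega)$, but with the medium grains replaced by their $ur$-neighborhoods. The second consequence gives $\ol Y_e(\wt\omega)\le\ol Y{}^+_e(\omega)$. Thus, outside the excluded events,
\[
\mathbf 1_{\Delta_Q}\le\sum_e\Big(|Y_e(\wt X)-\ol Y_e(\wt\omega)|+\big(\ol Y{}^+_e(\omega)-\ol Y_e(\omega)\big)+|\ol Y_e(\omega)-Y_e(X)|\Big).
\]
By \eqref{eq:good}, the first and third terms together contribute at most $\eta_0/4$ in expectation. By Lemmas~\ref{lem:thick} and~\ref{lem:grains}(c), the middle terms contribute at most $2n_*\alpha'\epsilon_M(8^Ju)$. Now (C5) gives \eqref{eq:defect}.

\smallskip
\emph{Step 4: changing the types.}
Starting with all blocks of source type, change them to target type one at a time. When $Q$ is changed, add to the large target grains the sprinkling of the concentric disk of radius $20L$. This disk contains $Q_{13}$. We show that the probability of a coarse crossing never decreases.

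Consider the configuration in which $Q$ has been changed but its sprinkling has not been added. Define the following events.
\begin{itemize}
\item $\sN$: there is no coarse crossing.
\item $\sW$: there is a coarse crossing if $Q_{13}$ is added as an object.
\item $\sN_0$: there is no coarse crossing if the links of all blocks in $Q_6$, and the objects coming from those blocks, are removed.
\item $\sZ$: for every block $Q'$ in $Q_6$, the event $D_{Q'}$ fails and no link of $Q'$ is source-open or target-open.
\end{itemize}
Changing the type destroys a crossing only on $\sN\cap\sW\cap(D_Q\cup\Delta_Q)$. Adding the sprinkling creates one with probability at least $q\,\P[\sN\cap\sW]$.

The links and objects of blocks in $Q_{12}$ are irrelevant to $\sW$, since they lie in $Q_{13}$. Hence $\sW$ does not depend on the small points contained in the interior of $Q_9$. The events $D_Q$ and $\sZ$ depend only on those points. Condition on everything else. Since $D_Q$ is increasing and $\sN,\sN_0,\sZ$ are decreasing, the Harris inequality gives
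\begin{gather*}
\P[D_Q\cap\sN\cap\sW]\le\tfrac q2\,\P[\sN\cap\sW],\\
\P[\sN\cap\sW]\ge\P[\sZ\cap\sN_0\cap\sW]\ge\P[\sZ]\,\P[\sN_0\cap\sW].
\end{gather*}
Apply (C3) to the target grains and to the preimages of the source grains. Together with the Harris inequality, this gives $\P[\sZ]\ge c_2^2$.

The event $\Delta_Q$ depends on the small points in the interior of $Q_3$, while $\sN_0\cap\sW$ does not. As $\sN\subset\sN_0$, we obtain
\[
\P[\Delta_Q\cap\sN\cap\sW]\le\eta_0\,\P[\sN_0\cap\sW]\le\frac{\eta_0}{c_2^2}\,\P[\sN\cap\sW]=\frac q2\,\P[\sN\cap\sW].
\]
So the gain is at least the loss.

All the added grains lie in $V$ and have diameter in $(r,\rho_1]$. Their total intensity is at most $\frac\eps2\mu_\delta$. By Step~2, the left side in the proposition is at most $o(1)$ plus the probability of \eqref{eq:thickcross} with these grains added.

\smallskip
\emph{Step 5: removing the thickening.}
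For small $r$, we may replace the two end sets in \eqref{eq:thickcross} by the larger sets $\wt\varphi((a+\sigma)\ol\D)$ and $\C\setminus\wt\varphi((b-\sigma)\D)$.

For each $j\ge0$ with $2^jr\le\rho_1/16$, partition the plane into squares $S$ of side $2^jr$. The \emph{class} $(j,S)$ consists of the large target grains of diameter in $(2^jr,2^{j+1}r]$ whose lexicographically smallest point is in $S$. Its intensity has mass at most $m_*$. Its thickened grains lie in the disk $B(x_S,4\cdot2^jr)$. Classes whose disk misses $\Omega$ are irrelevant.

Process the other classes one at a time. Remove the thickening from the grains of the class, and add the sprinkling of its disk, without thickening. To compare probabilities, condition on everything except the class and its sprinkling. Removing the thickening can matter only if there is no crossing without the class, but there is one after adding its disk.

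In that case the loss is at most $2\alpha'\epsilon_2(22/k)$, by Lemmas~\ref{lem:thick} and~\ref{lem:grains}(c). The subsequent sprinkling gains at least $qe^{-m_*}$, from the event that the class is empty and the sprinkling is not. By (C2), the crossing probability does not decrease. Again the added grains lie in $V$, have diameter in $(r,\rho_1]$, and have total intensity at most $\frac\eps2\mu_\delta$.

The remaining relevant thickened grains have diameter larger than $\rho_1/16$. By Lemmas~\ref{lem:thick} and~\ref{lem:grains}(c), removing their thickening costs at most $\zeta/2$ if $r$ is small enough. In the final configuration, small grains have intensity $\beta\mu_\delta+\nu_\delta$. Large grains have intensity at most $\alpha'\mu_\delta$, because $\beta+\eps\le\alpha'$. This configuration is dominated by $\P_{\beta,r}$, which completes the proof.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:comparison}}

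First fix $\varphi$ and $\wt\varphi$. The univalent maps on $\D$ form a path-connected space: the maps $\varphi(0)+(\varphi(tz)-\varphi(0))/t$ join $\varphi$ to an affine map as $t\downarrow0$. Hence there are univalent maps $\varphi=\varphi_0,\dots,\varphi_N=\wt\varphi$ with $|\varphi_{i+1}'/\varphi_i'-1|\le\eta$ on $c\ol\D$. Let $\sigma=\min\{a'-a,b-b'\}/N$ and
\[
\cC_i=\cC(\varphi_i;a+i\sigma,b-i\sigma,c).
\]

Fix $\zeta>0$. Choose scales $1=r_0>r_1>\dots>r_{2N}$ successively, so that Proposition~\ref{prop:step} applies to each of the $N$ deformations with $\rho=r_{j-1}$, $r=r_j$ and error $\zeta/N$. Let $\delta$ be small. By Lemma~\ref{lem:good} and Fubini's theorem, some $\beta\in[\alpha,\alpha+\eps]$ is good for at least $N$ of the scales $r_1,\dots,r_{2N}$.

Pass through these scales in decreasing order. At the first $N$ good scales, apply Proposition~\ref{prop:step} to replace $\cC_i$ by $\cC_{i+1}$. At the other scales, use only that $\P_{\beta,r_j}$ dominates $\P_{\beta,r_{j-1}}$. This gives
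\[
\P_\alpha[\cC_0]\le\P_{\beta,r_0}[\cC_0]\le\P_{\beta,r_{2N}}[\cC_N]+\zeta\le\P_{\alpha'}[\cC(\wt\varphi;a',b',c)]+\zeta.
\]

It remains to prove uniformity over $\cF$. If it failed, we could choose violating sequences $\delta_n\to0$, $\varphi_n\to\varphi$ and $\wt\varphi_n\to\wt\varphi$. For small $t>0$ and large $n$,
\begin{align*}
\cC(\varphi_n;a,b,c)&\subset\cC(\varphi;a+t,b-t,c+t),\\
\cC(\wt\varphi;a'-t,b'+t,c+t)&\subset\cC(\wt\varphi_n;a',b',c').
\end{align*}
This contradicts the result for the fixed maps $\varphi,\wt\varphi$. \qed

\section{Identification of the limit}\label{sec:limit}

Throughout this section, $0<\alpha<\alpha_c$.

\subsection{Clusters do not reach the boundary}

For an open set $U$, let $T(U;d,u)$ be the $\P_\alpha$-probability that the grains contained in $U$ contain a path from a point at distance at least $d$ from $U^c$ to a point at distance at most $u$ from $U^c$.

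\begin{proposition}\label{prop:boundary}
For every $d>0$ and every open disk $D_0$,
\[
\lim_{u\to0}\ \limsup_{\delta\to0}\ \sup_U T(U;d,u)=0,
\]
where $U$ ranges over the open subsets of $D_0$ with connected complement.
\end{proposition}

We will use the following elementary fact. In a simply connected subdomain of a fixed disk, a connected set at distance at least $t$ from the boundary has hyperbolic diameter at most $C(t)$. Indeed, it is covered by a bounded number of disks of radius $t/2$ centered on it, each of bounded hyperbolic diameter.

\begin{proof}
Suppose that the limit is positive. Let $\cF_1$ be the compact family of univalent maps $\D\to D_0$ with $|\varphi'(0)|\ge3d/4$. We first show that there is $\theta>0$ such that, for every $b\in(\frac12,1)$, there is $c\in(b,1)$ with
\begin{equation}\label{eq:touch}
\limsup_{\delta\to0}\ \sup_{\varphi\in\cF_1}\P_\alpha[\cC(\varphi;\tfrac13,b,c)]\ge2\theta.
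\end{equation}

Fix a finite $d/4$-net of $D_0$. A path as in the definition of $T$ starts within $d/4$ of a net point $z$ whose distance to $U^c$ is at least $3d/4$. Let $\varphi$ map $\D$ onto the component of $U$ containing $z$, with $\varphi(0)=z$. By the Schwarz lemma, $\varphi\in\cF_1$ and the path starts in $\varphi(\frac13\ol\D)$. By Koebe's theorems, $\varphi(b\ol\D)$ is at distance at least $u_0=u_0(b,d)>0$ from $U^c$. So the path leaves $\varphi(b\D)$ when $u<u_0$.

Up to that time, the path uses grains that meet $\varphi(b\ol\D)$. Suppose that such a grain lies in $U$ but not in $\varphi(c\D)$. By the elementary fact, it comes within $u_1$ of $U^c$, where $u_1\to0$ as $c\to1$. In particular its diameter is at least $u_0/2$ when $c$ is close to $1$. By Lemma~\ref{lem:grains}(c), the mass of these grains is arbitrarily small, uniformly in $U$, when $c$ is close to $1$. A union bound over the net proves \eqref{eq:touch}.

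Now fix $\alpha<\alpha_1<\alpha_2<\alpha_c$. Let $f(\gamma)$ be the $\P_\gamma$-probability that $\frac12\ol\D\lra\C\setminus\D$ in the grains contained in $2\D$. Let $\cK$ be the component of $\C\setminus\D$ in the union of this set and these grains. By Proposition~\ref{prop:sub}(b), there is $c_3>0$ such that, for small $\delta$ and all $\gamma\le\alpha_2$,
\[
\P_\gamma[\cK\cap\tfrac34\ol\D=\emptyset]\ge c_3.
\]
Choose an integer $n\ge4/(\theta c_3)$ and put $\eps_1=(\alpha_2-\alpha_1)/n$. Apply Lemma~\ref{lem:grains}(b) at radii $t,4t,16t,\dots$, up to $\frac14$. It shows that for some $t>0$ and all small $\delta$, a Poisson process of intensity $\eps_1\mu_\delta$ has, with probability at least $\frac12$, a grain in $2\D$ covering any prescribed disk $B(x,t)$ with $x\in\ol\D$.

Let $\cF_2$ be the compact family of univalent maps $\D\to\D$ with $\varphi(0)=0$ and $|\varphi'(0)|\ge\frac34$. By the elementary fact, we can choose $b'\in(\frac12,1)$ such that, for each $\varphi\in\cF_2$, every path from $\varphi(\frac12\ol\D)$ to $\varphi(b'\partial\D)$ comes within $t$ of $\partial\varphi(\D)$. Take $b\in(b',1)$, then $c$ from \eqref{eq:touch}, and then $c'\in(c,1)$. Theorem~\ref{thm:comparison}, applied to $\cF_1\cup\cF_2$, provides arbitrarily small $\delta$ for which
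\begin{equation}\label{eq:alltouch}
\P_{\alpha_1}[\cC(\varphi;\tfrac12,b',c')]\ge\theta\qquad\text{for all }\varphi\in\cF_2.
\end{equation}

Fix such a $\delta$, and let $\gamma\in[\alpha_1,\alpha_2]$. Condition on $\cK$, on the event that it misses $\frac34\ol\D$. The component $U$ of $\C\setminus\cK$ containing $0$ is the image of some $\varphi\in\cF_2$, and $\varphi(\frac12\ol\D)\subset\frac12\ol\D$. The grains contained in $U$ are still a Poisson process with their original intensity, because $\cK$ is determined by the grains that meet it.

By \eqref{eq:alltouch}, with conditional probability at least $\theta$ these grains join $\frac12\ol\D$ to a point $x$ within distance $t$ of $\cK$. There is no crossing in this configuration, but a grain covering $B(x,t)$ would create one. Hence
\[
f(\gamma+\eps_1)-f(\gamma)\ge c_3\theta/2.
\]
Summing $n$ such increments gives $f(\alpha_2)\ge2$, a contradiction.
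\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}(i)}

We use the coupling (F3), with the grains of $\nu_\delta$ sampled independently. All grains and loops below are contained in $D$. We call the fillings in (F2) the \emph{CLE disks}.

Let $\Gamma$ be a polygonal path from a point outside $\ol D$ to a point of $D$. Let $\cK(\Gamma)$ be the union of $D^c$, $\Gamma$ and the CLE disks that meet $\Gamma$. This set is closed by (F2).

\begin{lemma}\label{lem:noglue}
For every closed disk $\Sigma$, the probability that $\Sigma\cap\cK(\Gamma)=\emptyset$ while the grains contain a path from $\Sigma$ to $\Gamma$ tends to $0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Fix $d>0$ and $0<r<d/2$. Let $\cK_r$ be the component of $D^c\cup\Gamma$ in the union of this set and the grains of diameter larger than $r$. By Lemma~\ref{lem:coupling}, w.h.p.\ $\cK_r\subset\cK(\Gamma)^{(d)}$. Given $\cK_r$, the grains contained in $U=\C\setminus\cK_r$ form a Poisson process with their original intensity.

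Suppose that $\dist(\Sigma,\cK_r)\ge d$. Stop a path from $\Sigma$ to $\Gamma$ when it first comes within $2r$ of $\cK_r$. Every grain meeting the stopped path is contained in $U$. For a grain of diameter at most $r$, this follows from its size. A larger grain that met $\cK_r$ would be part of $\cK_r$. So the upper limit of the probability in the lemma is at most
\[
\P[0<\dist(\Sigma,\cK(\Gamma))\le2d]+\limsup_{\delta\to0}\sup_UT(U;d,2r).
\]
Let $r\to0$, using Proposition~\ref{prop:boundary}, and then let $d\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For a Brownian loop $\ell$, let $F(\ell)$ be the CLE disk containing it, and let $C_\delta(\ell)$ be the lattice cluster containing the corresponding grain. We first show that for fixed $r,d>0$, w.h.p.
\begin{equation}\label{eq:upper}
C_\delta(\ell)\subset F(\ell)^{(d)}\qquad\text{for all $\ell$ of diameter larger than $r$}.
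\end{equation}

There are finitely many such loops. Fix one, and choose $0<d'\le d$ with $d'<\dist(F(\ell),D^c)$. Consider a point $x$ at distance exactly $d'$ from $F(\ell)$. Let $F_x$ be the CLE disk containing $x$, or $\{x\}$ if there is none. The complement of $F_x$ is open and connected, and it contains $F(\ell)$. So there is a polygonal path $\Gamma$ with rational vertices, running from outside $\ol D$ to the interior of the filling of $\ell$, that avoids $F_x$.

Then $x\notin\cK(\Gamma)$, so $x$ is interior to a rational disk $\Sigma$ disjoint from $\cK(\Gamma)$. Finitely many such disks cover the compact set $\{x:\dist(x,F(\ell))=d'\}$. There are only countably many possible pairs $(\Gamma,\Sigma)$. Thus, with probability arbitrarily close to $1$, all the pairs needed belong to a fixed finite list.

For the pairs chosen for $\ell$, w.h.p.\ $C_\delta(\ell)$ meets $\Gamma$ by Lemma~\ref{lem:coupling}, and it then misses $\Sigma$ by Lemma~\ref{lem:noglue}. Since $C_\delta(\ell)$ is connected and contains a grain close to $\ell$, this proves \eqref{eq:upper}.

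Next let $S$ be a closed Jordan disk in the interior of $F(z)$, with $z$ in its interior. By (F4), $S$ lies in the interior of the filling of a finite connected subcluster of Brownian loops. By (F4) and Lemma~\ref{lem:coupling}, w.h.p.\ the corresponding grains belong to one cluster whose filling contains $S$. Therefore
\begin{equation}\label{eq:lower}
S\subset F_\delta(z)\qquad\text{w.h.p.}
\end{equation}

In particular, the diameter of $F_\delta(z)$ is bounded away from $0$ in probability. By Proposition~\ref{prop:sub}(a), its cluster contains a grain of diameter larger than $r$, with probability tending to $1$ as $\delta\to0$ and then $r\to0$. On that event, $F_\delta(z)$ is the filling of one of the clusters in \eqref{eq:upper}.

The filling of $F(\ell)^{(d)}$ decreases to $F(\ell)$ as $d\downarrow0$. For small $d$ it therefore misses $z$, unless $F(\ell)=F(z)$. It follows that w.h.p.\ $F_\delta(z)$ lies in any prescribed neighborhood of $F(z)$. Since $\partial F(z)$ is a Jordan curve, this and \eqref{eq:lower} give the Hausdorff convergence of both $F_\delta(z)$ and $\partial F_\delta(z)$.
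\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

We close with three remarks on what the argument leaves open.

\medskip
\noindent\textbf{The critical intensity.} The finite-size criterion in the proof of Lemma~\ref{lem:boost} is an open condition in $\alpha$. Hence, if $\alpha_c>0$, no truncation percolates at $\alpha_c$, and Proposition~\ref{prop:sub} holds there too. We do not identify the scaling limit at $\alpha_c$, because the proof needs room to increase the intensity. For Bernoulli percolation with $0<\alpha_c<\frac12$, the results of~\cite{MSW17} suggest a limit described by $\CLE_{16/\kappa}$. We also do not know whether the countable exceptional set in Corollary~\ref{cor:bernoulli} is empty.

\medskip
\noindent\textbf{Other planar models.} Rotational and reflection symmetry enter only through the crossing theorem used in Lemma~\ref{lem:boost}. We expect the method to apply to other periodic Poisson models whose large grains converge to filled Brownian loops, once Lemma~\ref{lem:grains} and Proposition~\ref{prop:sub} are available.

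\medskip
\noindent\textbf{Three dimensions.} Proposition~\ref{prop:boundary} uses the Riemann mapping theorem to transfer boundary behavior between arbitrary simply connected domains. There is no counterpart of this step in three dimensions. Our argument does not decide whether the gluing found in~\cite{CD25} is confined to the critical intensity.

\end{document}
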